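\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{{\mathrm e}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{\bf \textsc{Scaling limits of graphs grown by local rules}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We grow a graph of bounded degree by repeatedly selecting one of its pieces and substituting a small connected graph for it. The selection is made according to positive weights, which may depend in an arbitrary way on a bounded neighbourhood of the piece. R\'emy's algorithm and the $k$-ary growing trees are the simplest examples. Under a combinatorial irreducibility assumption, we prove that these graphs, rescaled by a power $\alpha$ of their size, converge almost surely in the Gromov-Hausdorff-Prokhorov topology to a compact geodesic space of Hausdorff dimension $1/\alpha$. No branching property is needed, the interaction may be arbitrarily strong, and the substitutions may create cycles. As special cases we obtain scaling limits for all finite-range reweightings of R\'emy's algorithm, for vertex-splitting trees of bounded degree, and for the duals of random Apollonian networks.
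\end{abstract}

\medskip
\noindent \emph{\textbf{Keywords:} random growing graphs, scaling limits, interacting particle systems, Gromov-Hausdorff-Prokhorov topology}

\medskip
\noindent \emph{\textbf{AMS subject classifications:} 60F15, 60K35, 05C80}

\section{Introduction}

\noindent \textbf{The model.} The $k$-ary growing trees of Haas and Stephenson \cite{HS15} are built by repeating one local operation: an edge is selected uniformly and a star with $k+1$ edges is put in its place. The case $k=2$ is R\'emy's algorithm \cite{Rem85}. We allow general operations of this kind, in the language of hyperedge replacement \cite{DKH}, and we let the selection depend on the surroundings.

Fix a finite set of \emph{types}, each with a positive integer \emph{arity}. A \emph{complex} $G$ is a finite set of \emph{cells} attached to \emph{junctions}. Each cell has a type and contains as many distinct junctions as the arity of this type. These junctions are numbered and are called its \emph{ports}. Two cells are adjacent if they share a port, and complexes are always connected for this relation. We write $|G|$ for the number of cells, and $B_L(v)$ for the complex formed by the cells within distance $L$ of $v$. An ordinary graph is a complex in two ways: one can take its edges as cells and its vertices as junctions, or the opposite.

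A \emph{production} for a type $a$ is a complex $H$ with as many distinguished and numbered junctions as the arity of $a$, each belonging to exactly one cell of $H$. We call them the ports of $H$. To \emph{substitute} $H$ for a cell $v$ of type $a$ is to remove $v$ and to glue the ports of $H$ to those of $v$.

A \emph{rule} consists of finitely many productions for each type, a range $R\geq 1$, and weights $r(v,H)>0$, defined for every production $H$ for the type of $v$. The weight $r(v,H)$ depends only on $H$ and on the isomorphism class of $B_R(v)$ pointed at $v$. The rule defines a sequence $(G_n,n\geq0)$ as follows:
\begin{enumerate}
\item[$\bullet$] \textsc{Step 0}: $G_0$ is an arbitrary complex.
\item[$\bullet$] \textsc{Step} $n$: in $G_{n-1}$, choose a pair $(v,H)$ with probability proportional to $r(v,H)$ and substitute $H$ for $v$.
\end{enumerate}
We view $G_n$ as the set of its cells with the adjacency distance, and let $\mu_n$ be the uniform probability on this set. A production may consist of a single cell, in which case it just changes a type. The growth can thus be driven by a finite-range spin system with positive rates, running on the growing graph.

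\bigskip

\noindent \textbf{Scaling limits.} R\'emy's trees grow at speed $n^{1/2}$ towards the Brownian continuum random tree \cite{Ald93,CH13}. It is shown in \cite{HS15} that the $k$-ary trees grow at speed $n^{1/k}$, in probability, towards a fragmentation tree of dimension $k$. Scaling limits are also known for the models of Ford, of Marchal, and of Chen, Ford and Winkel \cite{Ford,Mar08,CFW}, for regenerative growth processes \cite{HMPW,PRW}, and for several extensions of the $k$-ary model \cite{RW,HS21}. S\'enizergues \cite{Sen} proved almost sure convergence for a wide family of such algorithms, which includes the $k$-ary trees.

These results rely on two exact properties. The first is that different parts of the graph evolve independently once their sizes are known, which gives access to Markov branching trees \cite{HM12} or to urn schemes. It is lost, in general, when the weight of an edge depends on its neighbours. The second is that the length of an edge after many steps is a \emph{sum} of lengths of later edges, which produces martingales. It is lost when a substitution offers several ways across the piece that it replaces, since sums then become minima of sums. For that situation the closest work is that of Khristoforov, Kleptsyn and Triestino \cite{KKT}. They prove convergence in law for hierarchical graphs built generation by generation and weighted by an independent multiplicative cascade.

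Our main result is that neither property is needed for a scaling limit to exist. We only assume a form of irreducibility, which does not involve the weights. A complex is \emph{derived} from a type $a$ if it can be obtained from one cell of type $a$ by finitely many substitutions, possibly none. Its ports are those of the initial cell. A \emph{passage} is a type together with an unordered pair of distinct port numbers. A \emph{route} with $n$ steps is a sequence $x_0,v_1,x_1,\ldots,v_n,x_n$, where the $x_i$ are distinct junctions, $x_{i-1}$ and $x_i$ are ports of the cell $v_i$, and $v_i\neq v_{i+1}$. Its $i$-th step crosses $v_i$ \emph{along} the passage defined by $x_{i-1}$ and $x_i$. The rule is \emph{irreducible} if at least one passage exists and if, from every type, one can derive:
\begin{enumerate}
\item[(I1)] for each type $a$, a complex containing a cell of type $a$;
\item[(I2)] for each passage $\pi$, a complex in which every route between two ports crosses some cell along $\pi$;
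\item[(I3)] a complex whose ports belong to pairwise distinct cells.
\end{enumerate}

\begin{theo}\label{thmain}
For every irreducible rule there is an exponent $\alpha\in(0,1]$ such that, for every initial complex,
$$\left(\frac{G_n}{|G_n|^{\alpha}},\mu_n\right)\ \overset{\mathrm{a.s.}}{\underset{n\to\infty}\longrightarrow}\ (\G,\mu)$$
for the Gromov-Hausdorff-Prokhorov (GHP) topology. Here $\G$ is a random compact geodesic space and $\mu$ is a probability measure with full support. The Hausdorff dimension of $\G$ is almost surely $1/\alpha$.
\end{theo}

Since $\alpha$ does not depend on $G_0$, a spin system driving the growth cannot produce two phases with different exponents, however low its temperature.

\bigskip

\noindent \textbf{Three applications.} The first one shows that the convergence of \cite{HS15} survives any local bias in the choice of the edge. Constant weights give back the $k$-ary trees, with $\alpha=1/k$.

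\begin{cor}\label{corkary}
Let $k\geq2$. In the $k$-ary algorithm, select each edge with probability proportional to an arbitrary positive function of its neighbourhood of radius $R$. For some $\alpha\in(0,1]$, the resulting trees, divided by $n^\alpha$ and endowed with the uniform measure on their leaves, converge almost surely for the GHP topology to a compact $\R$-tree of dimension $1/\alpha$.
\end{cor}

The second one concerns the vertex-splitting trees of David, Dukes, J\'onsson and Stef\'ansson \cite{DDJS}. These are plane trees with degrees at most $D$. At each step a vertex is split into two adjacent vertices, each inheriting a possibly empty arc of consecutive edges. Each way of doing so which produces the degrees $i,j\leq D$ has weight $w_{i,j}=w_{j,i}$. The degree frequencies converge \cite{ST}, and the dimension was computed in \cite{DDJS} under scaling assumptions on correlation functions. To our knowledge, no scaling limit had been established for general weights.

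\begin{cor}\label{corsplit}
Let $D\geq3$ and let the weights be positive. For some $\alpha\in(0,1]$, vertex-splitting trees divided by $n^\alpha$ converge almost surely for the GHP topology to a compact $\R$-tree. Its dimension $1/\alpha$ is the ratio of the leading eigenvalues of the two matrices of Proposition \ref{propmatrix}. For $D=3$ and $m=w_{2,2}-2w_{1,3}$, it takes the value predicted in \cite{DDJS}:
$$\frac1\alpha=\frac{m+\sqrt{m^2+8w_{1,3}(w_{1,2}+3w_{2,3})}}{m+\sqrt{m^2+16\,w_{1,3}w_{2,3}}}.$$
\end{cor}

The third one has cycles at all scales. Start from the complete graph on four vertices and repeatedly replace a uniform vertex by a triangle. These cubic graphs are the planar duals of random Apollonian networks, in which distances are only logarithmic \cite{AM}.

\begin{cor}\label{corapo}
For some $\alpha\in(0,1/2]$, these cubic graphs divided by $n^\alpha$ converge almost surely for the GHP topology to a compact geodesic space of dimension $1/\alpha$.
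\end{cor}

\noindent \textit{Remark.} We do not identify the law of $\G$, and we compute $\alpha$ only for rules without interaction or cycles. A substitution never changes the number of cells at an existing junction. This excludes growing hubs, as in \cite{Mar08}, as well as subdivisions of surfaces.

\bigskip

\noindent \textbf{Organization of the paper.} Section \ref{sec:back} embeds the algorithm in continuous time and introduces the length and the mass of a cell. Section \ref{sec:horizon} provides a substitute for the branching property. Information travels at bounded speed, as in any finite-range particle system \cite{Lig}, while distances grow exponentially. Hence the \emph{entire} future of a cell is, with high probability, determined by a bounded neighbourhood. Section \ref{sec:order} gives the order of lengths and masses up to constants.

Section \ref{sec:cv} provides a substitute for martingales. We bound the ratio of the lengths at two different times from above and from below, and show that one of the two bounds can always be improved. The idea of improving a pair of comparison constants comes from the uniqueness proofs of Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} and of Gwynne and Miller \cite{GM}. The use of local configurations which every path must cross is in the spirit of van den Berg and Kesten \cite{BK}. Theorem \ref{thmain} is proved in Section \ref{sec:limit} and the corollaries in Section \ref{sec:ex}. An appendix contains a deterministic lemma on routes.

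\bigskip

\textbf{Until Section \ref{sec:ex}, an irreducible rule and $G_0$ are fixed. The positive constants $c$ and $C$ may change from line to line. They may depend on the parameters of a statement, but never on the environment, the cell or the times considered.}

\section{Background on GHP-topology and continuous time}\label{sec:back}

\subsection{Measured metric spaces}

Consider two compact metric spaces carrying Borel probability measures, and embed them isometrically in a common space. Take the larger of the Hausdorff distance between the images and the Prokhorov distance between the image measures. The GHP distance is the infimum of this quantity over all embeddings \cite{ADH}. We use two elementary facts. Moving every point by at most $\eps$ onto a closed subset, and pushing the measure forward, changes a space by at most $\eps$. On a fixed finite set, convergence of the distances and of the masses implies GHP convergence. We also recall that a compact Gromov-Hausdorff limit of geodesic spaces is geodesic \cite{BBI}.

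\subsection{Construction in continuous time}

The \emph{valence} of a junction is the number of cells that contain it. Let $V$ be the largest valence in $G_0$ and in the productions. An \emph{environment} is any complex with valences at most $V$. This class is stable under substitutions and under taking connected subcomplexes. On it, the weights take finitely many values, lying in some interval $[r_-,r_+]\subset(0,\infty)$. Fix $\Delta\geq2$ such that arities and valences are at most $\Delta$ and every cell has at most $\Delta-1$ neighbours. Then $|B_L(v)|\leq\Delta^L$.

The \emph{potential descendants} of a cell $v$ are $v$ itself, a copy of the cells of each production for $v$, and so on recursively. To each potential descendant $w$ and each production $H$ for $w$, attach an independent Poisson process on $\R_+\times[0,r_+]$ with Lebesgue intensity. Let $\xi_v$ be this whole family. Starting from an environment $G$, with independent families $(\xi_v)_{v\in G}$, we substitute $H$ for $w$ at an atom $(t,z)$ if $w$ is present and $z\leq r(w,H)$.

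This defines a Markov process $G(t)$, whose jump chain is $(G_n)$ when $G=G_0$. Let $\F_t$ be generated by the atoms up to time $t$. Let $v(t)$ be the complex formed by the descendants of $v$ present at time $t$. The \emph{history} of $v$ is the process $(v(t),t\geq0)$, with its genealogy. A superscript $(u)$ indicates a quantity computed for the process restarted at time $u$ from $G(u)$.

Two constructions depend on $\xi_v$ alone. First, say that $v$ is \emph{awake} at time $0$, and that each atom of an awake cell wakes up the cells of the corresponding production. Let $N_t(v)$ be the number of awake potential descendants at time $t$. It bounds both $|v(t)|$ and the number of substitutions in $v$ up to time $t$. It is dominated by a branching process with bounded rate and offspring, so there is $\Lambda_0$ such that, for every $p\geq1$,
\begin{equation}\label{awake}
\|N_t(v)\|_p\leq C_p\,\e^{\Lambda_0t}.
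\end{equation}
In particular there is no explosion.

Second, let $H$ be derived from the type of $v$, and let $u>0$. On the finitely many cells involved in a derivation of $H$, ask for the atoms of this derivation to occur in $[0,u]$, in the right order and with $z\leq r_-$, and for no other atom to occur in $[0,u]$. This event has positive probability and implies $v(u)=H$ in every environment. We say that it \emph{forces} $v$ to become $H$ at time $u$.

\subsection{Lengths and masses}

The distance between two junctions is the least number of steps of a route joining them. We treat two quantities simultaneously.
\begin{itemize}
\item[$\bullet$] \emph{Lengths.} For a passage $\pi$ of the type of $v$, the \emph{routes for $\pi$} in $v(t)$ are the routes of $v(t)$ between the two corresponding ports. We let $Z_t(v,\pi)$ be their least number of steps.
\item[$\bullet$] \emph{Masses.} Here $\pi$ is just the type of $v$, and $Z_t(v,\pi)=|v(t)|$. By convention, the only route for $\pi$ is then the list of all cells of $v(t)$, each being crossed along its own type.
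\end{itemize}
In both cases we write a route $\gamma$ as a list of $|\gamma|$ steps $(w,\pi')$. Its cells form a connected set, and each of them occurs at most $\Delta$ times. All routes for $\pi$ in $v(t)$ contain one common cell, namely the cell containing a fixed port of $v$. By Lemma \ref{lemproj},
\begin{equation}\label{min}
Z_{u+s}(v,\pi)=\min_{\gamma}\sum_{(w,\pi')\in\gamma}Z^{(u)}_s(w,\pi'),
\end{equation}
where $\gamma$ runs over the routes for $\pi$ in $v(u)$. In particular $Z_t\geq1$ is nondecreasing in $t$. Set
$$y_p(t)=\sup\|Z_t(v,\pi)\|_p,\qquad y=y_1,$$
where the supremum is over all environments, cells and $\pi$. Using a shortest route of $v(u)$ in (\ref{min}) gives $y(u+s)\leq y(u)y(s)$. By (\ref{awake}) and Fekete's lemma, there is a finite $\kappa$ such that
\begin{equation}\label{fekete}
\e^{\kappa t}\leq y(t)=\e^{\kappa t+o(t)}.
\end{equation}
We write $\kappa=\beta$ for lengths and $\kappa=\lambda$ for masses. A shortest route uses distinct cells, so $\beta\leq\lambda$. The exponent of Theorem \ref{thmain} will be $\alpha=\beta/\lambda$.

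\section{Expansion and decorrelation}\label{sec:horizon}

\subsection{Expansion}

\begin{lemma}\label{lemexp}
In the case of lengths, the following holds.
\begin{enumerate}
\item[(i)] For every integer $j\geq 1$, $\PP(Z_j(v,\pi)\leq cj)\leq\e^{-cj}$.
\item[(ii)] For every $A\geq1$ there is an integer $T$ such that, for every junction $x$ and every $n\geq1$, with probability at least $1-\e^{-An}$ every route $\gamma$ of $G(0)$ with $n$ steps starting at $x$ satisfies $\sum_{(w,\pi)\in\gamma}Z_T(w,\pi)\geq6n$.
\end{enumerate}
Consequently $\lambda\geq\beta>0$.
\end{lemma}

\begin{proof}
Let $x$ be a port of $v$. Say that there is a \emph{success} at $x$ during $[j,j+1]$ if the cell of $v(j)$ containing $x$ is forced, in this time interval, to become the complex given by (I3). Given $\F_j$, this has probability at least some $p_0>0$, and successes in different cells $v$ are independent. By (\ref{min}), each success adds at least one to the distance in $v(t)$ from $x$ to every other port of $v$. This proves (i).

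A route with $n$ steps has at least $n/\Delta$ distinct cells. So the sum in (ii) dominates a binomial variable with parameters $\lceil n/\Delta\rceil T$ and $p_0$. For large $T$ it is below $6n$ with probability at most $\e^{-cTn}$. There are at most $\Delta^{2n}$ such routes, which gives (ii).

Finally, apply (ii) at time $jT$ with $n=Z_{jT}(v,\pi)$. We get $\E[Z_{(j+1)T}]\geq3\,\E[Z_{jT}]$, so $\beta>0$.
\end{proof}

\subsection{The horizon of a cell}

The ball $B_L(v)$ is itself an environment, which we can run on its own with the same Poisson processes. Let $Z^{[L]}_s(v,\pi)$ be the value of $Z_s(v,\pi)$ in this smaller process.

\begin{prop}\label{prophor}
Let $A,p\geq1$. For every environment $G$, every cell $v$ and every $L\geq0$, there is an event $E_L(v)$, determined by $B_L(v)$ and $(\xi_w)_{w\in B_L(v)}$, on which $v$ has the same history in $G$ and in $B_L(v)$. Moreover
$$\PP\big(E_L(v)^c\big)\leq C\e^{-AL}\qquad\text{and}\qquad\big\|Z_s(v,\pi)-Z^{[L]}_s(v,\pi)\big\|_p\leq C\e^{-AL}y_p(s).$$
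\end{prop}

\begin{proof}
For bounded $L$ we take $E_L(v)=\emptyset$, so we may assume that $L$ is large. Let $T$ be given by Lemma \ref{lemexp} for $A'=12pA$.

We work in the process started from $B_L(v)$. At time $0$, call \emph{infected} the cells at distance exactly $L$ from $v$. Descendants of infected cells are infected. A healthy cell becomes infected if one of its atoms occurs while an infected cell lies within distance $R$ of it.

By induction on the atoms, every healthy cell is also present, with the same ports, in the process started from $G$. Indeed, valences never change, and a junction shared with a cell outside $B_L(v)$ belongs only to infected cells. So a ball of radius $R$ without infected cells is the same in both processes, and an atom of its centre is accepted in both or in neither. It thus suffices to show that, with high probability, no descendant of $v$ is ever infected.

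The \emph{depth} of a cell is the distance from the ports of $v$ to the nearest port of this cell. It is at least the depth of each of its ancestors. Put $n_j=2^j(L-1)$. Suppose that at time $jT$ all infected cells have depth at least $n=n_j$, as is the case for $j=0$. Say that round $j$ \emph{succeeds} if:
\begin{enumerate}
\item[(a)] no cell present at time $jT$ with depth at most $n/2$ has an infected descendant by time $(j+1)T$;
\item[(b)] every route with $\lfloor n/2\rfloor$ steps starting from a port of $v$ at time $jT$ has total length at least $6\lfloor n/2\rfloor\geq2n$ at time $(j+1)T$.
\end{enumerate}
Then, by Lemma \ref{lemproj}, all infected cells have depth at least $n_{j+1}$ at time $(j+1)T$. Moreover no descendant of $v$ is infected during the round. Indeed, the first one would be within distance $R$ of an infected cell outside $v$. That cell would have depth at most $R\leq n/2$, against (a).

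Given $\F_{jT}$, condition (b) fails with probability at most $\Delta\e^{-A'n/3}$. Suppose that (a) fails. For each healthy cell at time $jT$, consider the first infection among its descendants. It is caused by a descendant of another cell present at time $jT$, at distance at most $R$. Tracing back, we find $m=\lfloor n/(2R)\rfloor$ distinct cells present at time $jT$ with the following properties. The first has depth at most $n/2$, consecutive ones are within distance $R$, and their awake descendants have atoms at decreasing times in the round. There are at most $\Delta^{n+2}$ such sequences of cells. For each of them, the atoms form $m$ independent point processes, with intensities bounded by a constant $K=K(T)$ because of (\ref{awake}). So (a) fails with probability at most
$$\Delta^{n+2}\,\frac{(KT)^m}{m!}\leq C\e^{-A'n/3}.$$

Let $E_L(v)$ be the event that all rounds succeed, and let $F_j\in\F_{(j+1)T}$ be the event that round $j$ is the first to fail. We have shown that $\PP(F_j)\leq C\exp(-2pA2^jL)$, which gives the first bound. For the second, use $Z_s\leq Z_{(j+1)T+s}$ and (\ref{min}). In either process, the conditional $L^p$ norm of $Z_s$ given $\F_{(j+1)T}$ is at most $N_{(j+1)T}(v)\,y_p(s)$. Therefore
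$$\big\|Z_s-Z_s^{[L]}\big\|_p\leq2y_p(s)\sum_{j\geq0}\big\|N_{(j+1)T}(v)\big\|_{2p}\,\PP(F_j)^{1/(2p)}\leq C\e^{-AL}y_p(s).\qedhere$$
\end{proof}

\subsection{Three consequences}

\begin{lemma}\label{lemsum}
Let $p\geq2$ and let $\gamma$ be a deterministic route in an environment. Then
$$\Big\|\sum_{(w,\pi)\in\gamma}\big(Z_s(w,\pi)-\E[Z_s(w,\pi)]\big)\Big\|_p\leq C|\gamma|^{1/2}y_p(s).$$
\end{lemma}

\begin{proof}
Write $Z_s=\sum_{L\geq0}(Z_s^{[L]}-Z_s^{[L-1]})$ with $Z^{[-1]}_s=0$. The $L$-th term has norm at most $C\e^{-AL}y_p(s)$, and these terms are independent for cells at mutual distances larger than $2L$. We can split the steps of $\gamma$ into $\Delta^{2L+1}$ classes with this separation property. The Marcinkiewicz-Zygmund inequality, applied in each class, bounds the left-hand side by $C|\gamma|^{1/2}y_p(s)\sum_L\Delta^{2L}\e^{-AL}$. Take $A>2\log\Delta$.
\end{proof}

The next lemma says that the outside of a cell has no more influence than a bounded number of its descendants.

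\begin{lemma}\label{lembdry}
Let $H=v(u)$. Let $Z^H_{u+s}(v,\pi)$ be the value obtained when, from time $u$ on, the complex $H$ evolves on its own with the same Poisson processes. Then
$$\E\big[\,|Z_{u+s}(v,\pi)-Z^H_{u+s}(v,\pi)|\ \big|\ \F_u\big]\leq Cy(s),$$
where $C$ does not depend on $H$.
\end{lemma}

\begin{proof}
Let $w\in H$ be at distance $l$ from the cells of $H$ that contain a port of $v$. The ball $B_l(w)$ is the same in $H$ and in $G(u)$. So the two values of $Z^{(u)}_s(w,\pi')$ differ by at most $C\e^{-Al}y(s)$ in conditional mean. There are at most $\Delta^{l+1}$ such cells. Take $A>\log\Delta$ and use (\ref{min}).
\end{proof}

A \emph{property} of a cell is a measurable condition on its history.

\begin{lemma}\label{lempeierls}
There are $\delta_0\in(0,1/2)$ and $c_0,C>0$ such that the following holds. Suppose that every cell of every environment has a given property with probability at least $1-\delta_0$. Then, for every cell $v$ and every $n\geq 1$, with probability at least $1-C\e^{-c_0n}$, every connected set $S\ni v$ of at least $n$ cells contains at least $c_0|S|$ cells with the property.
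\end{lemma}

\begin{proof}
Take $A=10\log\Delta$. Call $w$ \emph{good} if $E_L(w)$ holds and $w$ has the property in $B_L(w)$. A good cell has the property in the true process. A cell is bad with probability at most $\delta=\delta_0+C\Delta^{-10L}$. Fix $L$ large and then $\delta_0$ small, so that $2\e\Delta^{4L+1}\delta^{1/2}\leq\e^{-1}$.

Let $S'\ni v$ be a maximal subset of $S$ with mutual distances larger than $2L$. It has $m\geq|S|\Delta^{-2L}$ cells, and it is connected for the relation of being within distance $4L+1$. There are at most $(\e\Delta^{4L+1})^m$ such sets of size $m$. The cells of such a set are good independently, so half of them are bad with probability at most $2^m\delta^{m/2}$. Summing over $m\geq n\Delta^{-2L}$ gives the result.
\end{proof}

\section{The order of lengths and masses}\label{sec:order}

The goal of this section is the following two-sided estimate, valid for lengths and for masses.

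\begin{prop}\label{proporder}
For every $p\geq 1$ we have $y_p(t)\leq C_p\e^{\kappa t}$. For every $\delta>0$ there is $x_0>0$ such that, for all environments, cells and $t\geq0$,
$$\PP\big(Z_t(v,\pi)\geq x_0\e^{\kappa t}\text{ for all }\pi\big)\geq1-\delta.$$
\end{prop}

Until it is proved, we normalize by $M(t)=\e^{\kappa t}\sup_{s\leq t}\e^{-\kappa s}y(s)$. This function satisfies
\begin{equation}\label{M}
y(t)\leq M(t)=\e^{\kappa t+o(t)},\qquad M(t-u)\leq\e^{-\kappa u}M(t).
\end{equation}

\subsection{Moments}

\begin{lemma}\label{lemmom}
For every $p\geq1$, $y_p(t)\leq C_pM(t)$.
\end{lemma}

\begin{proof}
We argue by induction over the powers of two, the case $p=1$ being (\ref{M}). Use a shortest route of $v(u)$ in (\ref{min}), and apply Lemma \ref{lemsum} given $\F_u$. This gives
$$y_p(u+s)\leq y_p(u)\,y(s)+C\,y_{p/2}(u)^{1/2}\,y_p(s).$$
By induction $y_{p/2}(u)^{1/2}\leq\e^{\kappa u/2+o(u)}$. Since $\kappa>0$, we can fix $u$ so that $Cy_{p/2}(u)^{1/2}\leq\e^{\kappa u}/2$. The locally bounded function $f=y_p/M$ then satisfies $f(u+s)\leq C+f(s)/2$, so it is bounded.
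\end{proof}

\subsection{Unavoidable cells}

The next lemma is where (I1) and (I2) are used. A feature which has positive probability in \emph{one} environment is shown to occur, with high probability, on \emph{every} route in \emph{every} environment.

\begin{lemma}\label{lemtoll}
Let $B,g,p,\delta>0$. There is an integer $u_1$ with the following property. Let $s,s'\geq u_1$, let $\theta,\theta'\in[-B,B]$, and fix $\pi_0$. For a cell $w$ of the type of $\pi_0$, put
$$F(w)=\theta\,\frac{Z_s(w,\pi_0)}{M(s)}+\theta'\,\frac{Z_{s'}(w,\pi_0)}{M(s')}.$$
Suppose that $\PP(F(w)\geq3g)\geq p$ for some cell of some environment. Then for every cell $v$ of every environment, with probability at least $1-\delta$, every route in $v(u_1)$, for every $\pi$, has a step $(w,\pi_0)$ with $F^{(u_1)}(w)\geq g$.
\end{lemma}

\begin{proof}
\textit{Several cells at once.} Let $m\geq1$. We first show that, when $s$ and $s'$ are large, any $m$ or fewer cells of the type of $\pi_0$, in any environment, all satisfy $F\geq g$ with probability at least some $p_m>0$.

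Let $F^H(w)$ be the value of $F(w)$ when $H=w(u)$ evolves on its own from time $u$ on. By Lemma \ref{lembdry} and (\ref{M}), $\E[|F-F^H|\mid\F_u]\leq CB\e^{-\kappa u}$. Fix $u$ so large that
\begin{equation}\label{close}
\PP\big(|F-F^H|>g\mid\F_u\big)\leq\frac{(p/2)^m}{4m}.
\end{equation}
Then fix $n_1$ with $\PP(N_u(w)>n_1)\leq p/4$. In the environment of the assumption, the event $\{F^{w(u)}\geq2g,\ N_u(w)\leq n_1\}$ has probability at least $p/2$. So there is a deterministic complex $H$, derived in at most $n_1$ substitutions, for which $\PP(F^H\geq2g)\geq p/2$.

In an arbitrary environment, force all our cells to become $H$ at time $u$. The probability of this is bounded below, since $H$ ranges in a finite set. The variables $F^H$ are then independent, so they are all at least $2g$ with conditional probability at least $(p/2)^m$. The claim follows from (\ref{close}).

For each type $a$, let $H_a$ be the complex derived from $a$ given for $\pi_0$ by (I2), or by (I1) in the case of masses. Call a cell of type $a$ a \emph{toll} if it has become $H_a$ at time $1$ and all cells of $H_a$ with the type of $\pi_0$ satisfy $F^{(1)}\geq g$. By forcing and by the claim, any $\Delta$ or fewer cells are all tolls with probability at least some $p_*>0$.

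\smallskip

\textit{Barriers.} A \emph{barrier} for $\pi$ is a set of at most $\Delta$ cells of $v(u)$ which meets every route for $\pi$. Let $K$ and $L$ be integers, and let $u=(K+1)J$. We claim that, with probability tending to one as the integer $J$ tends to infinity, uniformly in the environment, there are $K$ barriers at mutual distances larger than $2L$ in $G(u)$.

For masses every cell is a barrier. By (I1), (I3) and forcing, $|v(t)|$ increases in each unit of time with conditional probability bounded below. The claim follows, since degrees are bounded.

For lengths, let $x$ be one of the two ports of $\pi$. For $1\leq i\leq K$, let $c_i$ be the cell of $v(iJ)$ containing $x$, and let $S_i$ be the set of its other ports. A route for $\pi$ starting at $x$ reaches $S_i$ through descendants of $c_i$. So the descendants of $c_i$ at time $u$ that contain a junction of $S_i$ form a barrier. With probability tending to one there is a success at $x$, in the sense of the proof of Lemma \ref{lemexp}, during each interval $[iJ,(i+1)J]$. The sets $S_i$ are then disjoint. Apply Lemma \ref{lemexp}(i) at time $KJ$ to the at most $K\Delta^2$ cells containing a junction of $\bigcup_iS_i$. With probability tending to one, any two of these junctions are at distance larger than $2L+2$ in $G(u)$. This proves the claim.

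\smallskip

\textit{Conclusion.} Condition on $\F_u$, and suppose that the $K$ barriers exist. For each of their cells $w$, decide whether $w$ is a toll in the process started from $B_L(w)$. By Proposition \ref{prophor}, this agrees with the true answer except with probability $C\e^{-L}$. For large $L$, each barrier therefore consists of such local tolls with probability at least $p_*/2$, independently of the other barriers. So, except with probability
$$(1-p_*/2)^K+CK\Delta\e^{-L},$$
some barrier consists of true tolls. In that case, by Lemma \ref{lemproj}, every route for $\pi$ in $v(u+1)$ crosses a toll, and it has the required step by the choice of $H_a$. Choose $K$, then $L$, then $J$, take a union bound over $\pi$, and set $u_1=u+1$.
\end{proof}

\subsection{Proof of Proposition \ref{proporder}}

Fix $\rho>0$ and consider a time $t$ with $y(t)\geq\rho M(t)$. For some environment, some cell and some $\pi_0$, we have $\E[Z_t]\geq\rho M(t)/2$. By Lemma \ref{lemmom} and the Paley-Zygmund inequality, $\PP(Z_t\geq\rho M(t)/4)\geq c\rho^2$. Apply Lemma \ref{lemtoll} with $F=Z_t/M(t)$. For every $\delta>0$ we get $u_1$ and $g>0$, depending only on $\rho$ and $\delta$, such that in every environment
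\begin{equation}\label{low}
\PP\big(Z_{u_1+t}(v,\pi)\geq gM(t)\text{ for all }\pi\big)\geq1-\delta.
\end{equation}
For $t<u_1$ this is obtained by decreasing $g$, since $Z\geq1$.

Take $\rho=1/2$ and $\delta=\delta_0$, and apply Lemma \ref{lempeierls} at a time $u$ to the property in (\ref{low}). Every route for $\pi$ in $v(u)$ has at least $Z_u(v,\pi)/\Delta$ distinct cells. If $Z_u(v,\pi)$ exceeds a suitable constant, then with conditional probability at least $1/2$ each route contains at least $c_0Z_u(v,\pi)/\Delta$ cells with the property. Otherwise we use the cell common to all routes. In both cases (\ref{min}) gives
$$\E\big[Z_{u+u_1+t}(v,\pi)\mid\F_u\big]\geq cM(t)\,Z_u(v,\pi).$$
Iterating, $y(j(u_1+t))\geq(cM(t))^j$ for all $j$. By (\ref{fekete}) this forces $cM(t)\leq\e^{\kappa(u_1+t)}$.

So $\e^{-\kappa t}y(t)$ is bounded on the set of times where it is at least half of its running supremum. Hence it is bounded, and $\e^{\kappa t}\leq y(t)\leq M(t)\leq C\e^{\kappa t}$. The moment bound now follows from Lemma \ref{lemmom}. The estimate (\ref{low}) holds for all $t$, with $\rho=1/C$, and it gives the lower bound. \qed

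\section{Almost sure convergence of lengths and masses}\label{sec:cv}

Set $X_t(v,\pi)=\e^{-\kappa t}Z_t(v,\pi)$.

\begin{prop}\label{propcv}
In every environment, $X_t(v,\pi)$ converges almost surely to a positive limit $X_\infty(v,\pi)$. All moments of $\sup_{t\geq0}X_t(v,\pi)$ are bounded uniformly in the environment.
\end{prop}

Fix $h\geq0$ and write $X'_t=X_{t+h}$. No constant below depends on $h$. Let $0\leq b^-\leq b^+$ and $\eta,q\in[0,1/2]$. We say that $(b^-,b^+,\eta,q)$ \emph{holds at time $t$} if, for every cell of every environment, with probability at least $1-q$,
\begin{equation}\label{comp}
b^-X_t(v,\pi)-\eta\ \leq\ X'_t(v,\pi)\ \leq\ b^+X_t(v,\pi)+\eta\qquad\text{for all }\pi.
\end{equation}
By Proposition \ref{proporder}, this forces $b^-\leq B$ for some constant $B$. Put $\Lambda=\Lambda_0+1$.

\subsection{Improving the comparison constants}

Such a comparison propagates to later times. The error terms become much smaller, and the two constants move closer unless they are already close.

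\begin{lemma}\label{lemstep}
There is a constant $C_1$ and, for each $\eps\in(0,1)$, there are $c_\eps\in(0,\eps]$, $t_\eps$ and $u_\eps$, with the following property. Let $t\geq t_\eps$ and $u\geq u_\eps$, and suppose that $(b^-,b^+,\eta,\e^{-2\Lambda u})$ holds at time $t$. Then
$$\Big(\max(b^--C_1\eta+c^-,0),\ \ b^++C_1\eta-c^+,\ \ \e^{-\kappa u/2},\ \ \e^{-12\Lambda u}\Big)$$
holds at time $t+u$ with $c^-=c^+=0$. If $b^+-b^-\geq\eps$, it also holds for one of the two choices $(c^-,c^+)=(c_\eps,0)$ and $(c^-,c^+)=(0,c_\eps)$.
\end{lemma}

\begin{proof}
Say that an event is \emph{almost certain} if, for every $A$, it fails with probability $O(\e^{-Au})$, uniformly in everything but $\eps$ and $A$. By (\ref{awake}), it is almost certain that $|v(u)|\leq\e^{\Lambda u}$. Put $\zeta=\e^{\kappa u/8}$.

For a step $(w,\pi')$ of $v(u)$, write $X$ and $X'$ for $X^{(u)}_t(w,\pi')$ and $X^{(u)}_{t+h}(w,\pi')$. Fix $\pi$. By (\ref{min}),
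$$S:=\e^{\kappa u}X_{t+u}(v,\pi)=\min_\gamma\sum_\gamma X,\qquad S':=\e^{\kappa u}X'_{t+u}(v,\pi)=\min_\gamma\sum_\gamma X'.$$
The following three events are almost certain.

\smallskip

(a) \textit{All the variables $X$ and $X'$ are at most $\zeta$.} This follows from the moment bounds and a union bound.

\smallskip

(b) \textit{At most $\zeta$ cells of $v(u)$ violate (\ref{comp}).} Let $L$ be the largest integer with $\Delta^{2L}\leq\zeta^{1/2}$. It is of order $u$. By Proposition \ref{prophor}, it is almost certain that every cell of $v(u)$ has the same history as in its ball of radius $L$. In that ball, which is an environment, it violates (\ref{comp}) with probability at most $\e^{-2\Lambda u}$. By independence, the probability that some $m$ cells at mutual distances larger than $2L$ all do so is at most $(\e^{\Lambda u}\e^{-2\Lambda u})^m$. If there are no such cells, the violators are covered by $m$ balls of radius $2L$, so there are at most $m\zeta^{1/2}$ of them. Since $m$ is an arbitrary constant, (b) is almost certain.

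\smallskip

(c) \textit{Every route $\gamma$ satisfies $|\gamma|\leq C(\sum_\gamma X+\zeta)$ and $|\gamma|\leq C(\sum_\gamma X'+\zeta)$.} This follows from Lemma \ref{lempeierls} with $n=\lceil\zeta\rceil$ and the lower bound of Proposition \ref{proporder}. Here $C$ does not depend on $\eps$.

\smallskip

Now suppose that $b^+-b^-\geq\eps$. Fix $\pi_0$, and take as environment a single cell of its type. One of the two events $X'_t\leq(b^-+\eps/2)X_t$ and $X'_t\geq(b^-+\eps/2)X_t$ has probability at least $1/2$. Accordingly, put
$$F=(b^-+\eps)X_t-X'_t\quad\text{(upper case)},\qquad\text{or}\qquad F=X'_t-b^-X_t\quad\text{(lower case)}.$$
On the event in question, $F\geq\eps X_t/2$. By Proposition \ref{proporder}, there is $g=g(\eps)\in(0,1)$ such that $\PP(F\geq3g)\geq1/4$. Since $M(t)$ is of order $\e^{\kappa t}$ and $b^-\leq B$, Lemma \ref{lemtoll} applies with $\delta=\delta_0$. It gives an integer $u_1=u_1(\eps)$, and we take $t_\eps=u_1$.

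Let $n(\gamma)$ be the number of steps $(w,\pi_0)$ of $\gamma$ with $F^{(u)}(w)\geq g$. These steps satisfy $X'\leq b^+X-g$ in the upper case, and $X'\geq b^-X+g$ in the lower case. A fourth event is almost certain.

\smallskip

(d) \textit{Every route $\gamma$ satisfies $n(\gamma)\geq c'S-C'\zeta$, where $c',C'>0$ depend on $\eps$.} Let $\bar\gamma$ be the projection of $\gamma$ on $v(u-u_1)$, as in Lemma \ref{lemproj}. Apply Lemma \ref{lempeierls} at time $u-u_1$ to the conclusion of Lemma \ref{lemtoll}. Almost certainly, $n(\gamma)\geq c|\bar\gamma|-\zeta$ for all $\gamma$. On the other hand, apply Lemma \ref{lemsum}, with $p$ arbitrarily large, to a shortest route $\gamma_0$ of $v(u-u_1)$. Almost certainly,
$$S\leq C\e^{\kappa u_1}\big(|\gamma_0|+|\gamma_0|^{1/2}\zeta^{1/2}\big)\leq C\e^{\kappa u_1}\big(|\bar\gamma|+\zeta\big).$$
These two bounds give (d).

\smallskip

We now work on these events. Let $\gamma$ realize the minimum $S$. By (a) and (b),
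$$S'\leq\sum_\gamma X'\leq b^+S+\eta|\gamma|+\Delta\zeta^2,$$
and in the upper case we may subtract $g\,n(\gamma)$ from the right-hand side. Set $c_\eps=\min(gc',\eps)$. By (c) and (d),
$$S'\leq(b^++C\eta-c^+)S+C'\zeta^2,$$
with $c^+=0$ in general and $c^+=c_\eps$ in the upper case.

Next, let $\gamma$ realize the minimum $S'$. In the same way,
$$S'=\sum_\gamma X'\geq b^-S-\eta|\gamma|-B\Delta\zeta^2,$$
and in the lower case we may add $g\,n(\gamma)$. Hence $(1+C\eta)S'\geq(b^-+c^-)S-C'\zeta^2$, with $c^-=0$ in general and $c^-=c_\eps$ in the lower case. Since $b^-+c^-\leq B+1$, this gives
$$S'\geq\big(b^-+c^--C(B+1)\eta\big)S-C'\zeta^2.$$
Divide both bounds by $\e^{\kappa u}$, and note that $C'\zeta^2\e^{-\kappa u}\leq\e^{-\kappa u/2}$ for large $u$.
\end{proof}

\subsection{Proof of Proposition \ref{propcv}}

Fix $\eps\in(0,1)$. For some $u_0\geq u_\eps$, put
$$u_j=2^ju_0,\quad t_0=t_\eps,\quad t_{j+1}=t_j+u_j,\quad q_j=\e^{-6\Lambda u_j},\quad\eta_0=0,\quad\eta_{j+1}=\e^{-\kappa u_j/2}.$$
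Choose $u_0$ so large that $C_1\sum_j\eta_j\leq\eps$ and that all $\eta_j$ and $q_j$ are at most $1/2$. By Proposition \ref{proporder} there is $b_0^+$, independent of $h$, such that $(0,b_0^+,0,q_0)$ holds at time $t_0$.

Applying Lemma \ref{lemstep} repeatedly, we obtain quadruples $(b_j^-,b_j^+,\eta_j,q_j)$ holding at the times $t_j$. We use the improved form as long as $b_j^+-b_j^-\geq\eps$. Each improvement reduces this width by $c_\eps$, while the terms in $\eta_j$ add at most $2\eps$ in total. So the width falls below $\eps$ after a number of steps bounded independently of $h$. From then on we use the unimproved form. It applies at time $t_j$ to every $u\in[u_j,3u_j]$, and so it covers every time in $[t_{j+1},t_{j+2}]$.

We conclude that there is an interval $[b^-,b^+]$ of length at most $3\eps$, depending on $h$, such that $(b^-,b^+,C\e^{-ct},C\e^{-ct})$ holds at all times $t\geq C$. The constants depend on $\eps$ but not on $h$.

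This interval contains $1$. Indeed, for fixed $i$ and $t\to\infty$, with probability tending to one,
$$(b^-)^iX_t-o(1)\leq X_{t+ih}\leq(b^+)^iX_t+o(1).$$
If $b^+<1$ or $b^->1$, this contradicts Proposition \ref{proporder} for large $i$. Therefore, for all $h\geq0$ and $t\geq C$,
\begin{equation}\label{cauchy}
\PP\big(|X_{t+h}-X_t|>3\eps X_t+C\e^{-ct}\big)\leq C\e^{-ct}.
\end{equation}
So $X_t$ converges in probability. Its limit $X_\infty$ is positive and has uniformly bounded moments, by Proposition \ref{proporder}.

Letting $h\to\infty$, we can replace $X_{t+h}$ by $X_\infty$ in (\ref{cauchy}). The Borel-Cantelli lemma gives almost sure convergence along every arithmetic progression of times. Since $\e^{\kappa t}X_t$ is nondecreasing, the convergence holds along all times.

Finally take $\eps=1/6$. Outside the event in (\ref{cauchy}) we have $X_t\leq2X_\infty+C$. On that event, H\"older's inequality bounds the $L^p$ norm of $X_t$ by an exponentially small quantity. Summing over integer times and using monotonicity again, we bound the moments of $\sup_tX_t$. \qed

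\section{The limiting space}\label{sec:limit}

We now start from $G_0$. We reserve the letters $X$ and $Z$ for lengths. For $w\in G(j)$ we write $W^{(j)}(w)$ for the limit of the normalized mass, and we set $W=\lim\e^{-\lambda t}|G(t)|\in(0,\infty)$.

Let $\eps>0$. We have $\E[|G(j)|]\leq C\e^{\lambda j}$. So Proposition \ref{propcv}, the bound (\ref{awake}) and the Borel-Cantelli lemma show that almost surely, for all large integers $j$, all $w\in G(j)$ and all $\pi$,
\begin{equation}\label{unif}
\sup_{s\geq0}X^{(j)}_s(w,\pi)\leq\e^{\eps j},\qquad W^{(j)}(w)\leq\e^{\eps j},\qquad N^{(j)}_1(w)\leq\e^{\eps j}.
\end{equation}

\subsection{Gromov-Hausdorff-Prokhorov convergence}

Let $d_t$ be the distance between junctions in $G(t)$. Two cells are at the same distance as their first ports, up to an error of one, so we may work with junctions. If $x\neq x'$ are junctions of $G(j)$, then by Lemma \ref{lemproj} and Proposition \ref{propcv} the limit
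$$D(x,x')=\lim_{t\to\infty}\e^{-\beta t}d_t(x,x')=\e^{-\beta j}\min_\gamma\sum_{(w,\pi)\in\gamma}X^{(j)}_\infty(w,\pi)$$
exists and is positive. Here $\gamma$ runs over the routes of $G(j)$ from $x$ to $x'$. Let $\G_\infty$ be the completion for $D$ of the set of all junctions ever created.

\begin{lemma}\label{lemdiam}
Let $0<\eps<\beta/2$. Almost surely, for all large $j$, all $w\in G(j)$ and all $t\geq j$, any two junctions belonging to descendants of $w$ at time $t$ are at $d_t$-distance at most $C\e^{\beta t}\e^{-(\beta-2\eps)j}$.
\end{lemma}

\begin{proof}
Take a descendant $w'$ of $w$ at time $t$, and let $w_i$ be its ancestor at the integer time $i\in[j,t]$. By (\ref{unif}), a port of $w_{i+1}$ is joined to any port of $w_i$ by a route of $G(i+1)$ with at most $\e^{\eps i}$ steps. At time $t$, each of these steps has length at most $\e^{\eps(i+1)}\e^{\beta(t-i-1)}$. Moreover the ports of $w'$ are within distance $\e^{\eps t}$ of those of $w_{\lfloor t\rfloor}$. Summing over $i$ gives the bound.
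\end{proof}

\noindent \textbf{Proof of Theorem \ref{thmain} (convergence part).} A \emph{lineage} is a sequence $(w_j)_{j\geq0}$ with $w_j\in G(j)$ and $w_{j+1}$ descending from $w_j$. By Lemma \ref{lemdiam}, the ports of $w_j$ converge in $\G_\infty$. This defines a continuous map on the compact space of lineages. Its image contains every junction, so it is all of $\G_\infty$, which is therefore compact.

Masses are additive, so there is a probability measure $\nu$ on lineages with
$$\nu(w_j=w)=\e^{-\lambda j}\,W^{(j)}(w)/W.$$
Let $\mu$ be its image in $\G_\infty$. It has full support, because all these masses are positive.

Fix $j$. In $\e^{-\beta t}G(t)$, send each descendant of a cell $w\in G(j)$ to the first port of $w$. Do the same in $\G_\infty$, through the lineages. By Lemma \ref{lemdiam}, both spaces are within GHP distance $C\e^{-(\beta-2\eps)j}$ of a measured space carried by the junctions of $G(j)$. The distances and masses of the first of these two finite spaces converge to those of the second as $t\to\infty$. Letting $t$ and then $j$ tend to infinity, we find that $\e^{-\beta t}G(t)$, with its uniform measure, converges almost surely to $(\G_\infty,\mu)$.

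Since $|G(t)|\sim W\e^{\lambda t}$ and $(G_n)$ is the jump chain, the theorem holds with $\alpha=\beta/\lambda$ and $\G=W^{-\alpha}\G_\infty$. This space is geodesic, being a limit of graphs whose edge lengths tend to zero. By Proposition \ref{propcv}, $\beta$ and $\lambda$ are also the almost sure growth rates for a single isolated cell. So they do not depend on $G_0$. \qed

\subsection{Hausdorff dimension}

We first need a polynomial lower tail for lengths. By Lemma \ref{lemexp}(i), every route for $\pi$ in $v(j)$ has at least $cj$ steps, except with probability $\e^{-cj}$. By Lemma \ref{lempeierls} and Proposition \ref{proporder}, each of these routes then contains a cell whose limiting lengths are all at least $x_0$, except with probability $C\e^{-cj}$. In that case $X_\infty(v,\pi)\geq x_0\e^{-\beta j}$. So there is $c_1>0$ such that, in every environment,
\begin{equation}\label{tail}
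\PP\big(X_\infty(v,\pi)\leq x\big)\leq Cx^{c_1},\qquad x>0.
\end{equation}

\noindent \textbf{Proof of Theorem \ref{thmain} (dimension part).} By Lemma \ref{lemdiam}, $\G_\infty$ is covered by $|G(j)|\sim W\e^{\lambda j}$ sets of diameter at most $C\e^{-(\beta-2\eps)j}$. Hence its dimension is at most $\lambda/\beta$.

For the lower bound, fix $\delta>0$ and put $j'=j+\lceil\delta j\rceil$. The \emph{gates} of $w\in G(j)$ are its descendants at time $j'$ that contain one of its ports. There are at most $\Delta$ of them. Call a lineage \emph{$j$-bad} if $w_{j'}$ is a gate of $w_j$, or if some gate $w'$ of $w_j$ satisfies $X^{(j')}_\infty(w',\pi)<\e^{-\delta j}$ for some $\pi$.

By (\ref{unif}), the first possibility has $\nu$-measure $O(\e^{\lambda j}\e^{-(\lambda-\eps)j'})$. By (\ref{tail}) and the Borel-Cantelli lemma, the second concerns at most $\e^{(\lambda-c_1\delta/2)j}$ cells $w_j$ for large $j$. So it has $\nu$-measure $O(\e^{(\eps-c_1\delta/2)j})$. Both bounds are summable when $\eps$ is small compared with $\delta$. Almost surely, $\nu$-almost every lineage is thus $j$-bad for only finitely many $j$.

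Let $z$ be the limit point of a lineage which is not $j$-bad. A route from a descendant of $w_{j'}$ to a cell not descending from $w_j$ must cross a gate of $w_j$ from one port to another. So every lineage avoiding $w_j$ has its limit point at distance at least $r_j=\e^{-\beta j'-\delta j}$ from $z$. By (\ref{unif}), the open ball with centre $z$ and radius $r_j$ has $\mu$-measure at most $\e^{-(\lambda-\eps)j}/W$. The mass distribution principle \cite{Fal} gives
$$\dim\G_\infty\geq\frac{\lambda-\eps}{\beta+\beta\delta+\delta}.$$
Let $\eps$ and then $\delta$ tend to zero. \qed

\section{Identification of the exponent and examples}\label{sec:ex}

\begin{prop}\label{propmatrix}
Consider an irreducible rule whose weights $r(a,H)$ depend only on the type and the production. Suppose that in each production the incidence graph between cells and junctions is a tree. Let $n_H(a')$ be the number of cells of type $a'$ in $H$. Let $n_H(\pi,\pi')$ be the number of steps along $\pi'$ of the unique route for $\pi$ in $H$. Then $\lambda$ and $\beta$ are the largest real eigenvalues of the matrices
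$$\mathsf A(a,a')=\sum_Hr(a,H)\big(n_H(a')-\mathbf 1_{\{a=a'\}}\big),\qquad\mathsf B(\pi,\pi')=\sum_Hr(a,H)\big(n_H(\pi,\pi')-\mathbf 1_{\{\pi=\pi'\}}\big),$$
where in the second formula $a$ is the type of $\pi$.
\end{prop}

\begin{proof}
The cells of $v(t)$, and the steps of the unique route for $\pi$ in $v(t)$, form multi-type branching processes. Their mean semigroups are $\e^{t\mathsf A}$ and $\e^{t\mathsf B}$. Now use (\ref{fekete}) and the Perron-Frobenius theorem.
\end{proof}

In the next two proofs the limit is an $\R$-tree, because the four-point condition passes to the limit.

\bigskip

\noindent \textbf{Proof of Corollary \ref{corkary}.} Take the edges as cells, with port $1$ on the side of the root. There is one type, one passage and one production, and the latter separates the two ports. So the rule is irreducible, and $|G_n|=kn+1$. If an edge has $N$ descendants, then $(k-1)(N-1)/k$ leaves have been created inside it. Hence the uniform measure on the leaves gives the same limiting masses to the cells of $G(j)$ as the uniform measure on the edges, and it has the same limit. For constant weights, Proposition \ref{propmatrix} gives $\lambda=k$ and $\beta=1$. \qed

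\bigskip

\noindent \textbf{Proof of Corollary \ref{corsplit}.} Take the vertices as cells and their degrees as types. Number the ports of each new vertex in cyclic order, from a uniformly chosen starting point. By splittings, one can insert a vertex of degree $2$ next to each port of any vertex. One can then attach leaves on either side of each inserted vertex, until it has any prescribed degree and is crossed along any prescribed passage. This gives (I1), (I2) and (I3). Each step adds one vertex, so Theorem \ref{thmain} and Proposition \ref{propmatrix} apply.

For $D=3$, the three passages of a vertex of degree $3$ play the same role and can be merged. The matrices, indexed by the degrees, are
$$\mathsf A=\begin{pmatrix}0&w_{1,2}&0\\2w_{1,3}&m&2w_{1,3}\\0&3w_{2,3}&0\end{pmatrix},\qquad\mathsf B=\begin{pmatrix}m&2w_{1,3}\\2w_{2,3}&0\end{pmatrix}.$$
Thus $\lambda^2-m\lambda=2w_{1,3}(w_{1,2}+3w_{2,3})$ and $\beta^2-m\beta=4w_{1,3}w_{2,3}$, which gives the formula. \qed

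\bigskip

\noindent \textbf{Proof of Corollary \ref{corapo}.} Take the vertices as cells. The productions are the triangle with all numberings of the ports of its three cells, with equal weights summing to one. Conditions (I1) and (I3) are clear.

For (I2), call the three cells $v_0,v_1,v_2$, with indices modulo $3$. Number their ports so that, in each $v_i$, the given passage $\pi$ joins the outer port to the junction shared with $v_{i+1}$. There are two routes between the outer ports of $v_i$ and $v_{i+1}$. The direct one crosses $v_i$ along $\pi$. The one through $v_{i+2}$ crosses $v_{i+1}$ along $\pi$. So the rule is irreducible.

We have $|G_n|=2n+4$ and $\lambda=2$. By always following the direct route, we bound lengths by a Yule process of rate one. Hence $\beta\leq1$ and $\alpha\leq1/2$. \qed

\appendix

\section{Routes, substitutions and projections}

\begin{lemma}\label{lemproj}
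Let $G'$ be obtained from a complex $G$ by substituting, for each cell $w$, a complex $H_w$ derived from its type. Let $x\neq x'$ be junctions of $G$.
\begin{enumerate}
\item[(i)] Cut a route of $G'$ from $x$ to $x'$ at the junctions of $G$. Each piece is a route between two ports of some $H_w$, and the corresponding cells $w$ form a route of $G$, called its projection.
\item[(ii)] The distance from $x$ to $x'$ in $G'$ is the minimum, over the routes of $G$ from $x$ to $x'$, of the sum over their steps of the distances in $H_w$ between the two ports used.
\end{enumerate}
\end{lemma}

\begin{proof}
A junction of $G'$ which is not a junction of $G$ belongs only to cells of one complex $H_w$. So each piece lies in a single $H_w$. A port of $H_w$ belongs to exactly one cell of $H_w$, and consecutive cells of a route are distinct. So consecutive pieces lie in different complexes. This proves (i), and shows that the distance in (ii) is at least the minimum.

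Conversely, concatenate shortest routes in the complexes $H_w$ along a route of $G$. Erasing loops and merging consecutive steps in the same cell yields a route of $G'$ with no more steps.
\end{proof}

For masses, the projection of the unique route is the unique route, and (\ref{min}) just expresses additivity.

\end{document}
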